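\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\bD{{\mathbb D}}
\def\bP{{\mathbb P}}
\def\bS{{\mathbb S}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\Vol{{\rm Vol}}

\title[Periods and the rational simplex problem]
{Periods and Irrationality in the rational simplex problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are spherical tetrahedra whose dihedral angles are rational
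multiples of $\pi$ and whose volume is an irrational multiple of $\pi^2$.
This answers a question of Cheeger and Simons. Such tetrahedra are dense among
all spherical tetrahedra, and their volumes span a vector space of infinite
dimension over $\Q$. We deduce that there are flat $SU(2)$ connections on closed
$3$-manifolds with irrational Chern--Simons invariant.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the arithmetic nature of the volumes of \emph{rational}
spherical simplices, those whose dihedral angles all lie in $\pi\Q$.
In \cite{CS} Cheeger and Simons asked whether the volume of a rational
tetrahedron in $\bS^3$ is always a rational multiple of $\pi^2$, and they expected
the answer to be negative. This became known as the rational simplex problem.
The volume is such a multiple for the fundamental domains of finite reflection
groups, and in \cite{KR} Kolpakov and Robins found further infinite families with
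this property. In the other direction, the scissors congruence class of a rational
tetrahedron can have infinite order modulo the class of the sphere, see Dupont
and Sah \cite{DS}. That does not decide the question, because the volume is not
known to separate these classes.

In the present paper we prove that the answer is negative. More precisely, fix any
nonempty open set of spherical tetrahedra, and consider its rational members whose
angles, divided by $\pi$, have denominators at most $N$. We show in
Theorem~\ref{mainthm} that, for all large $N$, their volumes span a $\Q$-vector
space of dimension at least $N^{1/13}$. A negative answer follows in every
dimension $n\geq 3$ (Corollary~\ref{alldim}). To our knowledge, the existence of a
rational simplex whose volume is an irrational fraction of the sphere was not
previously known in any dimension.

\smallskip

Our point of view resembles the approach of Fan, Fathizadeh and Marcolli \cite{FFM} to
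heat kernel coefficients. They regard the parameters of a metric as affine
variables, and they identify the quantity of interest as a period of a mixed Tate
motive built from a quadric and hyperplanes. The volume of a simplex is a period
of the same kind, by Goncharov \cite{Gon}, and its dependence on complex parameters
was studied by Aomoto \cite{Aom}. We take $x=e^{i\theta}$ as an affine variable,
where $\theta$ is one dihedral angle, so that rational tetrahedra lie over roots
of unity. The mixed Tate structure appears as a triangular differential system
in $x$. Triangularity gives us both the control of denominators and the
nonvanishing statement needed in a Diophantine argument.

The tools in that argument are classical. We use an auxiliary function with many
zeros, as in the Schneider--Lang method \cite{Lang}, and a Wronskian, as in the
Siegel--Shidlovskii method \cite{Shid}. We also use the principle that an integer
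polynomial of controlled height cannot be too small on an arc of the unit circle,
however large its degree; compare Borwein and Erd\'elyi \cite{BE}. What makes
the estimates close is the use of products of volumes from many different families.
If the volumes were rationally related, a fixed proportion of the linear conditions
on the auxiliary function would be superfluous, and it would have more zeros than
its degree in $x$ normally allows. The conclusion is a lower bound for the dimension
of a span, of the type obtained by Ball and Rivoal \cite{BR} for odd zeta values and
by Lai and Li \cite{LL} for Hurwitz zeta values.

\smallskip

The rational simplex problem arose from the question of whether the secondary
characteristic classes of flat bundles with compact structure group take
irrational values, see \cite{CS} and \cite{Dup}. For $SU(2)$ this is the question
of the rationality of Chern--Simons invariants of flat connections, see also
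\cite{KK}. We show in Corollary~\ref{CScor} that irrational values occur.

\section{Spherical tetrahedra and Gram matrices}

We write a tetrahedron in the unit sphere $\bS^3\subset\R^4$ as
$$ \Sigma=\{ y\in \bS^3\,:\, \langle n_k,y\rangle\geq 0,\ k=1,\ldots,4\}, $$
with linearly independent unit vectors $n_k$. Their Gram matrix $G$ has entries
$G_{kk}=1$ and $G_{kl}=-\cos\theta_{kl}$, where the $\theta_{kl}$ are the dihedral
angles. Thus tetrahedra are parameterized by the open set $\cT\subset(0,\pi)^6$
where $G$ is positive definite. We single out $\theta=\theta_{23}$, we put
$c=\cos\theta$, and we denote by $\varphi\in(0,\pi)^5$ the other five angles.
A prime denotes the derivative in $\theta$.

Let $\Delta=\det G$ and let $\Delta_{kl}$ be the cofactors of $G$. The vertices of
$\Sigma$ lie on the rays of the basis dual to $(n_k)$, whose Gram matrix is
$G^{-1}$. Together with the Jacobi identity
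$\Delta_{11}\Delta_{44}-\Delta_{14}^2=\Delta\sin^2\theta$, this shows that the
length $\ell$ of the edge with dihedral angle $\theta$ satisfies
\begin{equation}\label{length}
 \cos\ell=\frac{\Delta_{14}}{\sqrt{\Delta_{11}\Delta_{44}}},\qquad
 e^{2i\ell}=\frac{\Delta_{14}+i\sin\theta\,\sqrt\Delta}
 {\Delta_{14}-i\sin\theta\,\sqrt\Delta}.
\end{equation}
Differentiating, we obtain
\begin{equation}\label{eta}
 \eta:=\ell'=\frac{\Gamma}{\Delta_{11}\Delta_{44}\sqrt\Delta},
\end{equation}
where
$$ \Gamma=c\,\Delta\,\Delta_{14}+(1-c^2)\left(\Delta\,\partial_c\Delta_{14}
 -\tfrac12\,\Delta_{14}\,\partial_c\Delta\right) $$
is a polynomial with rational coefficients in the six cosines.

For later use, note that $\Delta$ is quadratic in $c$, with leading coefficient
$-\sin^2\theta_{14}$. In the special case $\theta_{12}=\theta_{34}=\beta$ and
$\theta_{13}=\theta_{14}=\theta_{24}=\pi/2$, one finds
\begin{equation}\label{ortho}
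 \Delta=\sin^4\beta-c^2,\qquad \Gamma=\cos^2\beta\,(\sin^4\beta-c^4).
\end{equation}
In particular, $\Gamma$ is not the zero polynomial.

\section{Volumes and periods}

\subsection{The volume as a period integral}

Consider the quadratic form $\cQ(\xi)=\xi^tG^{-1}\xi$ and the differential form
$$ \sigma_\xi=\sum_{k=1}^4(-1)^{k-1}\xi_k\,d\xi_1\wedge\cdots\wedge
\widehat{d\xi_k}\wedge\cdots\wedge d\xi_4 . $$
The volume form of $\bS^3$ pulls back to $\sigma_y/|y|^4$ under radial projection.
In the coordinates $\xi_k=\langle n_k,y\rangle$ this gives
\begin{equation}\label{period}
 \Vol(\Sigma)=\frac{1}{\sqrt\Delta}\int_{\xi_k\geq0,\ \sum\xi_k=1}
 \frac{\sigma_\xi}{\cQ(\xi)^2}.
\end{equation}
For algebraic $G$, this is a period of the complement of the quadric $\{\cQ=0\}$
in $\bP^3$, relative to the coordinate hyperplanes. The corresponding motive is
mixed Tate over $\bar\Q$, see \cite{Gon}.

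We only need the differential form of this structure, which is elementary.
The Schl\"afli formula \cite{Mil} states that $2\,d\Vol(\Sigma)$ is the sum, over
the edges, of the length times the differential of the dihedral angle. For fixed
$\varphi$, the function $v=2\Vol(\Sigma)$ therefore satisfies
\begin{equation}\label{system}
 v'=\ell,\qquad \ell'=\eta,\qquad \eta'=\chi\,\eta ,
\end{equation}
where, by \eqref{eta}, $\chi$ is a rational function of $x=e^{i\theta}$.

\smallskip
\subsection{The families and field extensions}

From now on we fix a nonempty open set $\cU\subset\cT$. Choose a point
$(\theta_0,\varphi_0)\in\cU$ where $\Gamma\neq0$. For $\rho>0$ put
$$ J_0=[\theta_0-\rho,\theta_0+\rho],\qquad J=[\theta_0-2\rho,\theta_0+2\rho],
\qquad \bD=\{\theta\in\C:|\theta-\theta_0|\leq2\rho\}. $$
We fix $\rho$, and a cube $\Phi$ around $\varphi_0$, so small that
$J\times\Phi\subset\cU$ and
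\begin{equation}\label{nonvan}
 \Gamma\,\Delta\,\Delta_{11}\,\Delta_{44}\neq0\quad\text{on }\bD\times\Phi .
\end{equation}
For $\varphi\in\Phi$, the functions $\eta$, $\ell$, $v$ then extend
holomorphically to a neighborhood of $\bD$, and $\eta$ has no zeros on $\bD$.

\begin{rem}\label{constants}{\rm
The proof has two large integer parameters, $s$ and $T$. We first fix $s$ and then
let $T\to\infty$. The positive constants $\kappa,\kappa_1,\kappa_2,\ldots$ depend
only on $\theta_0$, $\rho$ and $\Phi$, and the value of $\kappa$ may change from
one occurrence to the next. The constants implied in $O(\cdot)$ may also depend on
$s$ and on the data chosen along with $s$. They never depend on $T$ or on the
polynomials $P$ considered below.}
\end{rem}

\begin{lem}\label{families}
For every $s\geq1$ there are a multiple $M$ of $4$, with $M\leq\kappa_1s$, and
points $\varphi_1,\ldots,\varphi_s\in\Phi\cap\frac{2\pi}{M}\Z^5$, such that the
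$2s$ complex roots of the quadratic polynomials $c\mapsto\Delta(c,\varphi_j)$ are
distinct and different from $\pm1$.
\end{lem}

\begin{proof}
Suppose that $\varphi_1,\ldots,\varphi_{j-1}$ have been chosen, with roots
$c_1,\ldots,c_{2j-2}$. It suffices to choose $\varphi_j$ outside the zero set of
$$ {\rm disc}_c(\Delta)\cdot\Delta(1,\varphi)\,\Delta(-1,\varphi)
 \prod_{n=1}^{2j-2}\Delta(c_n,\varphi). $$
By \eqref{ortho}, no factor vanishes identically. The product is therefore a
nonzero polynomial in the five cosines of $\varphi$, of degree at most $\kappa s$
in each. It cannot vanish on a product of five sets that each have more than
$\kappa s$ elements. Since the cosine is injective on $(0,\pi)$, it is enough to
take $M$ so that each side of $\Phi$ contains more than $\kappa s$ multiples
of $2\pi/M$.
\end{proof}

We write $v_j,\ell_j,\eta_j,\chi_j$ for the functions of $\theta$ attached to
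$\varphi_j$. Let $\K=\Q(e^{2\pi i/M})\subset\C$, with ring of integers $\cO_\K$.
Then
$$ i\in\K,\qquad [\K:\Q]\leq\kappa_1s,\qquad \chi_j\in\K(x). $$
For $I\subset\{1,\ldots,s\}$ put $\eta_I=\prod_{j\in I}\eta_j$. Let
$\cF=\C(x,\eta_1,\ldots,\eta_s)$, a field of meromorphic functions near $\bD$
that is closed under differentiation.

\begin{lem}\label{indep}
The following hold.
\begin{enumerate}
\item If $I\neq I'$, then $\eta_I/\eta_{I'}\notin\C(x)$.
\item If $b_0+\sum_{j=1}^s b_j\eta_j=g'$, with $b_j\in\C$ and $g\in\cF$, then all
the $b_j$ vanish.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eta}, $\eta_j^2$ equals $\Delta(c,\varphi_j)$ times a square in
$\C(x)^*$. The map $c=(x+x^{-1})/2$ is unramified over $c\neq\pm1$. Hence, by
Lemma~\ref{families}, each $\Delta(c,\varphi_j)$ has a simple zero in $x\in\C^*$
at which the others do not vanish. This proves (1). It also shows that, for each
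$j$, there is an automorphism $\tau_j$ of $\cF$ over $\C(x)$ that changes the sign
of $\eta_j$ and fixes the other $\eta_k$. Since $\cF$ is algebraic over $\C(x)$,
$\tau_j$ commutes with differentiation.

In the situation of (2) we obtain $2b_j\,d\ell_j=d(g-\tau_jg)$. By \eqref{length},
$e^{2i\ell_j}$ belongs to $\cF$, and it is not constant because $\eta_j\neq0$.
Its logarithmic differential $2i\,d\ell_j$ thus has a nonzero residue on the
compact Riemann surface of $\cF$, and is not exact. So $b_j=0$ for $j\geq1$.
The same argument applied to $i\,d\theta=dx/x$ gives $b_0=0$.
\end{proof}

\smallskip
\subsection{The differential module}

Let $s\geq6$, and introduce indeterminates $V_j,L_j,H_j$ for $j=1,\ldots,s$.
Let $W$ be the $\K$-vector space with basis the monomials
$$ u_{j_1}u_{j_2}\cdots u_{j_6},\qquad j_1<\cdots<j_6,\qquad
 u_j\in\{V_j,L_j,H_j\}. $$
Let $W_0\subset W$ be the span of the monomials that only involve the $V_j$. Then
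\begin{equation}\label{dims}
 \dim W_0=\binom s6,\qquad R:=\dim W=3^6\binom s6\leq 2s^6 .
\end{equation}
The derivation $\nabla$ given by
$$ \nabla x=ix,\qquad \nabla V_j=L_j,\qquad \nabla L_j=H_j,\qquad
 \nabla H_j=\chi_jH_j $$
acts on $\cM=\K(x)\otimes W$. To $P\in\cM$ we associate the function $f_P(\theta)$
obtained by substituting $e^{i\theta},v_j,\ell_j,\eta_j$ for $x,V_j,L_j,H_j$.
By \eqref{system} we have $f_{\nabla P}=f_P'$.

\begin{prop}\label{socle}
Every nonzero $\K(x)$-subspace $\cN\subset\cM$ that is stable under $\nabla$
contains a monomial $H_I=\prod_{j\in I}H_j$, with $|I|=6$.
\end{prop}

\begin{proof}
Give $V_j,L_j,H_j$ the weights $2,1,0$, and order the monomials totally, in a way
compatible with the weight. Let $P\in\cN$ be a nonzero element whose leading
monomial $u$ is as small as possible, normalized so that $u$ has coefficient $1$.
Let $I$ be the set of $j$ such that $H_j$ divides $u$. Then
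$\nabla u=(\eta_I'/\eta_I)u$ plus terms of lower weight. Thus
$\nabla P-(\eta_I'/\eta_I)P\in\cN$ only involves monomials smaller than $u$, and
so it vanishes. After extending scalars to $\cF$, the element $Y=P/\eta_I$
satisfies $\nabla Y=0$.

Put $Z_j=H_j/\eta_j$, so that $\nabla Z_j=0$, and expand $Y$ in monomials in the
$V_j,L_j,Z_j$. In this basis
$$ \nabla=\frac{d}{d\theta}+X_0+\sum_{j=1}^s\eta_jX_j,\qquad
 X_0=\sum_{j=1}^s L_j\frac{\partial}{\partial V_j},\qquad
 X_j=Z_j\frac{\partial}{\partial L_j}, $$
where $d/d\theta$ acts on the coefficients. The components $Y_n$ of weight $n$
satisfy
$$ Y_n'+X_0Y_{n+1}+\sum_{j=1}^s\eta_jX_jY_{n+1}=0 . $$
Suppose that $Y_{n+1}$ has constant coefficients. Applying Lemma~\ref{indep}(2) to
each coefficient, we see that $X_jY_{n+1}=0$ for all $j\geq0$, and hence that $Y_n$
has constant coefficients. By descending induction, $Y$ has constant coefficients
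and is annihilated by all the $X_j$. It is then also annihilated by
$[X_j,X_0]=Z_j\,\partial/\partial V_j$. Hence $Y$ involves none of the $L_j$ or
$V_j$, that is,
$$ P=\sum_{|I'|=6} b_{I'}\,\frac{\eta_I}{\eta_{I'}}\,H_{I'},\qquad b_{I'}\in\C . $$
The coefficients of $P$ lie in $\K(x)$, so Lemma~\ref{indep}(1) leaves only the
term $I'=I$. Thus $|I|=6$ and $P=H_I$.
\end{proof}

\smallskip
\subsection{The expansions at roots of unity}

Let $q>M$ be a prime such that $J$ contains a point $2\pi a/q$ with $a\in\Z$.
Since $J\subset(0,\pi)$, every such $a$ is prime to $q$. Put
$\zeta_q=e^{2\pi i/q}$. The extension $\K(\zeta_q)/\K$ has degree $q-1$, and we
denote by $\sigma_a$ its automorphism $\zeta_q\mapsto\zeta_q^a$. The \emph{house}
of an algebraic number is the largest modulus of its conjugates.

After multiplying $\Gamma$, $\Delta_{11}\Delta_{44}$ and $\Delta$ by a fixed power
of $2$, we can write $\eta_j$ as a constant multiple of
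$A_j(x)B_j(x)^{-1}C_j(x)^{-1/2}$. Here $A_j,B_j,C_j\in\cO_\K[x,x^{-1}]$, and their
exponents and the houses of their coefficients are bounded by an absolute constant.
By \eqref{nonvan} they do not vanish at one primitive $q$-th root of unity.
By conjugation over $\K$, they vanish at none.

For a primitive $q$-th root of unity $\zeta$, define the formal power series with
constant term $1$
$$ E_j(z)=\frac{A_j(\zeta(1+z))}{A_j(\zeta)}
 \left(\frac{B_j(\zeta(1+z))}{B_j(\zeta)}\right)^{-1}
 \left(\frac{C_j(\zeta(1+z))}{C_j(\zeta)}\right)^{-1/2}, $$
and the operator
$$ (\cI g)(z)=-i\int_0^z\frac{g(w)}{1+w}\,dw . $$
For $P\in\K[x]\otimes W$, let
$$ P^\zeta(z)=\sum_{t\geq0}P^\zeta_t\,z^t,\qquad P_t^\zeta\in\K(\zeta)\otimes W, $$
be the result of the substitution $x\mapsto\zeta(1+z)$ and
$$ H_j\mapsto E_jH_j,\qquad L_j\mapsto L_j+(\cI E_j)H_j,\qquad
 V_j\mapsto V_j+(\cI1)L_j+(\cI^2E_j)H_j . $$
The construction is defined over $\K$, so that
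\begin{equation}\label{galois}
 P_t^{\zeta_q^a}=\sigma_a\big(P_t^{\zeta_q}\big).
\end{equation}
The substitution integrates the system \eqref{system}. Hence, for
$\theta_1=2\pi a/q\in J$ and the local coordinate $z=e^{i(\theta-\theta_1)}-1$,
we have the Taylor expansion
\begin{equation}\label{taylor}
 f_P(\theta)=\sum_{t\geq0}
 P_t^{\zeta_q^a}\big(v_j(\theta_1),\ell_j(\theta_1),\eta_j(\theta_1)\big)\,z^t .
\end{equation}

We write $\lambda_T={\rm lcm}(1,\ldots,T)$. By Chebyshev's estimate,
$\lambda_T\leq e^{\kappa T}$.

\begin{lem}\label{denoms}
There is a nonzero algebraic integer $\delta\in\K(\zeta)$ with the following
property. Let $m,T\geq1$, $0\leq n\leq mT$ and $0\leq t<T$ be integers, and let $u$
be a basis monomial of $W$. Then the coordinates of
$\lambda_T^{12}\,\delta^t\,(x^nu)^\zeta_t$ are algebraic integers of house at most
$(m\,e^{\kappa_2s})^T$.
\end{lem}

\begin{proof}
Take $\delta=4\prod_{j=1}^sA_j(\zeta)B_j(\zeta)C_j(\zeta)$. This product, and each
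of its partial products, has house at most $e^{\kappa s}$. The coefficient of $z^t$
in $A_j(\zeta(1+z))$ is an algebraic integer of house at most $\kappa^{t+1}$.
It follows that
$$ \frac{A_j(\zeta(1+\delta z))}{A_j(\zeta)}=1+4h(z), $$
where $h(0)=0$ and the coefficient of $z^t$ in $h$ is an algebraic integer of house
at most $e^{\kappa st}$. The same holds for $B_j$ and $C_j$. In $(1+4h)^{-1}$ and
$(1+4h)^{-1/2}$ the coefficient of $h^k$ is an integer of modulus at most $4^k$,
and $t$ has at most $2^t$ decompositions as an ordered sum of positive integers.
Hence the coefficient of $z^t$ in $E_j(\delta z)$ is an algebraic integer of house
at most $e^{\kappa st}$.

Next, we have
$$ (\cI g)(\delta z)=-i\delta\int_0^z\frac{g(\delta w)}{1+\delta w}\,dw . $$
Modulo $z^T$, each application of $\cI$ therefore introduces at most the
denominator $\lambda_T$, and it multiplies the largest house of a coefficient by at
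most $e^{\kappa sT}$. A nonzero coordinate of $(x^nu)^\zeta(z)$ is the product of
$\zeta^n(1+z)^n$ with six series taken from $1,\cI1,E_j,\cI E_j,\cI^2E_j$, so that
$\cI$ is applied at most twelve times. Finally,
$\binom nk\leq(mT)^k/k!\leq(me)^T$ for $k<T$. These bounds give the statement.
\end{proof}

\section{The irrationality}

We call $P\in\cM$ \emph{integral} if its coordinates lie in $\cO_\K[x]$. For such
a $P$, or for a single polynomial in $\cO_\K[x]$, let $\|P\|$ be the maximum, over
the embeddings $\K\to\C$, of the sum of the moduli of all the coefficients.
Note that $\|P\|\geq1$ if $P\neq0$. We measure the size of $f_P$ by
$$ S(P)=\max_{0\leq k<R}\ \max_{\theta\in J_0}\,\big|f_P^{(k)}(\theta)\big| . $$
We first prove an unconditional lower bound for $S(P)$. We then show that too many
linear relations among volumes would produce a $P$ that violates it.

\smallskip
\subsection{The lower bound}

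The point of the following estimate is that the degree only enters through its
logarithm.

\begin{prop}\label{lower}
Let $P\neq0$ be integral, of degree at most $d$ in $x$, with $d\geq2$. Then
$$ \log S(P)\geq-\frac{\pi}{\rho}\,[\K:\Q]\,R\,\log\|P\|-O(\log d). $$
\end{prop}

\begin{proof}
Fix a nonzero $g\in\cO_\K[x]$ such that $g\chi_j\in\cO_\K[x]$ for all $j$. The
elements $P_k=(g\nabla)^kP$ are integral, and $\|P_k\|\leq d^{O(1)}\|P\|$ for
$k\leq R$. Let $\mu$, with $1\leq\mu\leq R$, be the first index such that $P_\mu$
depends linearly on $P_0,\ldots,P_{\mu-1}$ over $\K(x)$. The span of
$P_0,\ldots,P_{\mu-1}$ is stable under $\nabla$, so by Proposition~\ref{socle} it
contains some $H_I$.

Choose a nonzero $\mu\times\mu$ minor $\Omega\in\cO_\K[x]$ of the matrix of
coordinates of $P_0,\ldots,P_{\mu-1}$. By Cramer's rule,
\begin{equation}\label{cramer}
 \Omega\,H_I=\sum_{k=0}^{\mu-1}\Omega_k\,P_k ,
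\end{equation}
where $\Omega_k$ is the same minor with $P_k$ replaced by $H_I$. The norms
$\|\Omega\|$ and $\|\Omega_k\|$ are at most $d^{O(1)}\|P\|^R$.

We evaluate \eqref{cramer} on $J_0$. There $|\eta_I|$ is bounded below by a
positive constant, and $f_{P_k}$ is a linear combination of
$f_P,\ldots,f_P^{(k)}$ with coefficients that are $O(1)$. Hence there is a number
$\Lambda=d^{O(1)}\|P\|^R$ such that $\|\Omega\|\leq\Lambda$ and
$$ |\Omega(e^{i\theta})|\leq\Lambda\,S(P)\qquad\text{for }\theta\in J_0 . $$
The product $\widetilde\Omega$ of the conjugates of $\Omega$ over $\Q$ is a nonzero
polynomial in $\Z[x]$. Its lowest nonzero coefficient has modulus at least $1$, so
Jensen's formula gives
$$ 0\leq\frac1{2\pi}\int_0^{2\pi}\log|\widetilde\Omega(e^{i\theta})|\,d\theta
 \leq[\K:\Q]\log\Lambda+\frac{\rho}{\pi}\log S(P), $$
where we used that $J_0$ has length $2\rho$.
\end{proof}

\smallskip
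\subsection{The auxiliary function}

We set
\begin{equation}\label{params}
 Q=\lceil s^4\log s\rceil,\qquad r=\frac{s^{1/3}}{\log s},\qquad
 \varepsilon=\frac1{2\cdot3^6},\qquad m=\sum_{Q<q\leq2Q}(q-1),
\end{equation}
where $q$ always denotes a prime. We take $s$ large. Then $Q>M$, the interval $J$
contains a point $2\pi a/q$ for each $q>Q$, and Chebyshev's estimates give
\begin{equation}\label{msize}
 \kappa_3\,s^8\log s\leq m\leq 2Q^2 .
\end{equation}
Our goal is to exclude the following condition.
\begin{quote}
$(*)$\ For every prime $q\in(Q,2Q]$ and every integer $a$ with $2\pi a/q\in J$,
the numbers $v_1(2\pi a/q),\ldots,v_s(2\pi a/q)$ span a vector space of dimension
at most $r$ over $\K(\zeta_q)$.
\end{quote}
If all rational tetrahedra had volume in $\pi^2\Q$, these dimensions would all be
equal to $1$.

\begin{prop}\label{aux}
Let $s$ be sufficiently large and suppose that $(*)$ holds. For every sufficiently
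large $T$ there is an integral $P\neq0$, of degree less than
$d=\lfloor(1-\varepsilon/2)\,mT\rfloor$ in $x$, such that
\begin{equation}\label{height}
 \log\|P\|\leq\kappa_4\,s\,T+O(\log T),
\end{equation}
and such that $f_P$ vanishes to order at least $T$ at every point $2\pi a/q\in J$
with $q\in(Q,2Q]$.
\end{prop}

\begin{proof}
For each $q$, let $U_q$ be the set of $u\in\K(\zeta_q)\otimes W_0$ such that
\begin{equation}\label{Uq}
 (\sigma_au)\big(v_1(2\pi a/q),\ldots,v_s(2\pi a/q)\big)=0
 \quad\text{whenever }2\pi a/q\in J .
\end{equation}
For fixed $a$, the left hand side is a $\sigma_a$-semilinear function of $u$. Its
values lie in the $\K(\zeta_q)$-span of the sixfold products of the numbers
$v_j(2\pi a/q)$, which has dimension at most $r^6$ by $(*)$. There are fewer than
$2Q$ values of $a$. Hence $U_q$ is a $\K(\zeta_q)$-subspace and, for large $s$,
$$ \dim U_q\geq\binom s6-2Qr^6\geq\frac12\binom s6=\varepsilon R . $$
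We can thus define $U_q$ inside $\K(\zeta_q)\otimes W$ by at most
$(1-\varepsilon)R$ linear forms with algebraic integer coefficients. We have no
bound on the size of these forms, but they do not depend on $T$.

We regard the $Rd$ coefficients of $P$ as unknowns in $\cO_\K$, and we impose
\begin{equation}\label{conditions}
 P_t^{\zeta_q}\in U_q\qquad\text{for }0\leq t<T\text{ and }q\in(Q,2Q].
\end{equation}
By \eqref{galois}, \eqref{taylor} and \eqref{Uq}, these conditions imply the
required vanishing of $f_P$.

Multiply each equation in \eqref{conditions} by the factor
$\lambda_T^{12}\delta^t$ of Lemma~\ref{denoms}. Then expand it in the
$\cO_\K$-basis $1,\zeta_q,\ldots,\zeta_q^{q-2}$ of the ring of integers of
$\K(\zeta_q)$; this multiplies houses by at most $O(1)$. We obtain at most
$(1-\varepsilon)RmT$ linear equations over $\cO_\K$. Since $\log m\leq\kappa s$,
their coefficients have house at most $e^{\kappa sT+O(1)}$.

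We now use Siegel's lemma (\cite{Lang}, Chapter~I, \S2). It states that $n_1$
homogeneous linear equations in $n_2>n_1$ unknowns, with coefficients in $\cO_\K$
of house at most $A\geq1$, have a nonzero solution in $\cO_\K$ of house at most
$C(Cn_2A)^{n_1/(n_2-n_1)}$, where $C$ only depends on $\K$. In our case, for
large $T$,
$$ \frac{n_1}{n_2-n_1}\leq\frac{(1-\varepsilon)mT}{\varepsilon mT/2-1}
 \leq\frac2\varepsilon . $$
As $\varepsilon$ is an absolute constant, this gives \eqref{height}.
\end{proof}

\smallskip
\subsection{The upper bound}

The zeros of $f_P$ along $J$ have density about $mT/2\pi$. This exceeds, by a fixed
factor, the mean density $d/2\pi$ available to a polynomial of degree $d$
in $e^{i\theta}$. The excess forces $f_P$ to be small.

\begin{prop}\label{upper}
For sufficiently large $s$, the element $P$ of Proposition~\ref{aux} satisfies
$$ \log S(P)\leq\log\|P\|-\frac{\varepsilon\rho}{4\pi}\,mT+O(\log T). $$
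\end{prop}

\begin{proof}
Let $0\leq k<R$ and put $h(\theta)=e^{-id\theta/2}f_P^{(k)}(\theta)$. The exponents
of $x$ in $P$ lie between $0$ and $d$. The functions $v_j,\ell_j,\eta_j$ and their
first $R$ derivatives are $O(1)$ on $\bD$. Hence
$$ \log|h(\theta)|\leq\log\|P\|+\frac d2\,|{\rm Im}\,\theta|+O(\log T)
 \qquad\text{on }\bD . $$
Moreover, $h$ vanishes to order at least $T-R$ at the points $2\pi a/q\in J$.

Let $\theta_1\in J_0$ be a point with $h(\theta_1)\neq0$. The disk of radius $\rho$
around $\theta_1$ lies in $\bD$, and the mean of $|{\rm Im}\,\theta|$ on its boundary
is $2\rho/\pi$. Jensen's formula gives
\begin{multline}\label{jensen}
 \log|h(\theta_1)|\leq\log\|P\|+\frac{\rho d}{\pi}+O(\log T)\\
 -(T-R)\sum_{Q<q\leq2Q}\ \sum_{a\in\Z}\log^+\frac{\rho}{|2\pi a/q-\theta_1|}.
\end{multline}
On either side of $\theta_1$, the $n$-th nearest point $2\pi a/q$ is at distance at
most $2\pi n/q$. With $X=\rho q/2\pi$, the inner sum is therefore at least
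$$ 2\sum_{n\geq1}\log^+\frac Xn\geq2\int_1^X\log\frac Xt\,dt=2(X-1-\log X)
 \geq\Big(1-\frac\varepsilon4\Big)\frac{\rho q}{\pi}, $$
provided that $s$ is large. The double sum in \eqref{jensen} is then at least
$(1-\varepsilon/4)\rho m/\pi$. Since $d\leq(1-\varepsilon/2)mT$ and
$|h(\theta_1)|=|f_P^{(k)}(\theta_1)|$, the statement follows.
\end{proof}

\smallskip
\subsection{The span of the volumes}

Comparing the two bounds gives the main result.

\begin{thm}\label{mainthm}
Let $\cU\subset\cT$ be a nonempty open set. Let $\cU_N$ be the set of tetrahedra in
$\cU$ all of whose dihedral angles have the form $\pi a/b$, with integers $a$ and
$1\leq b\leq N$. Then, for all sufficiently large $N$,
$$ \dim_\Q\ \sum_{\Sigma\in\cU_N}\Q\cdot\Vol(\Sigma)\ \geq\ N^{1/13}. $$
In particular, there are rational spherical tetrahedra with
$\Vol(\Sigma)\notin\pi^2\Q$, and they are dense in $\cT$.
\end{thm}

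\begin{proof}
Suppose that $(*)$ holds for some large $s$, and let $P$ be given by
Proposition~\ref{aux}. By Propositions~\ref{lower} and \ref{upper},
$$ \frac{\varepsilon\rho}{4\pi}\,mT\leq
 \Big(1+\frac\pi\rho\,[\K:\Q]\,R\Big)\log\|P\|+O(\log T). $$
We insert $[\K:\Q]\leq\kappa_1s$, $R\leq2s^6$ and \eqref{height}, divide by $T$,
and let $T\to\infty$. This gives $m\leq\kappa_5s^8$. By \eqref{msize} we conclude
that $\log s\leq\kappa_5/\kappa_3$. Thus $(*)$ fails for every sufficiently
large $s$.

For such $s$ there are, then, a prime $q\leq2Q$ and a point $2\pi a/q\in J$ such that
more than $r$ of the tetrahedra with angles $(2\pi a/q,\varphi_j)$ have linearly
independent volumes over $\K(\zeta_q)$, and hence over $\Q$. Since $M<Q$, these
tetrahedra belong to $\cU_{2Q}$. Given $N$, take the largest $s$ with $2Q\leq N$.
By \eqref{params} we have $\log r/\log N\to1/12$ as $N\to\infty$, which proves the
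dimension bound. The last assertion follows because $\pi^2\Q$ has dimension one and
$\cU$ is arbitrary.
\end{proof}

\begin{cor}\label{alldim}
For every $n\geq3$, the ratios $\Vol(\Sigma)/\Vol(\bS^n)$, where $\Sigma$ ranges
over the rational $n$-simplices in $\bS^n$, span a $\Q$-vector space of infinite
dimension.
\end{cor}

\begin{proof}
Let $C\subset\R^4$ be the cone over a rational tetrahedron $\Sigma$. The cone
$C\times\R_{\geq0}^{n-3}$ cuts out a simplex in $\bS^n$ whose dihedral angles are
those of $\Sigma$ together with right angles. The fraction of the sphere cut out
by a cone equals the standard Gaussian measure of the cone. For this simplex the
fraction is therefore $2^{3-n}\Vol(\Sigma)/\Vol(\bS^3)$, and
Theorem~\ref{mainthm} applies.
\end{proof}

\smallskip
\subsection{The Chern--Simons invariants}

Let $SU(2)^\delta$ denote $SU(2)$ with the discrete topology. The
Cheeger--Chern--Simons class gives a homomorphism
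$$ \hat c_2:H_3(SU(2)^\delta;\Z)\to\R/\Z . $$
Its value on the class of a closed oriented $3$-manifold with a flat $SU(2)$
connection is, up to sign, the Chern--Simons invariant of the connection.

We use the following consequence of the homological description of the scissors
congruence group of $\bS^3$ (\cite{Dup}, Chapters 1, 7 and 10; see also \cite{DS}).
If a polytope $\Sigma\subset\bS^3$ has vanishing Dehn invariant
$\sum_e\ell_e\otimes\theta_e\in\R\otimes_\Z\R/\pi\Z$, then there are an integer
$k\geq1$ and a class $\gamma\in H_3(SU(2)^\delta;\Z)$ such that
\begin{equation}\label{dupont}
 \hat c_2(\gamma)\equiv k\,\frac{\Vol(\Sigma)}{2\pi^2}\pmod\Q .
\end{equation}

\begin{cor}\label{CScor}
The Chern--Simons invariants of flat $SU(2)$ connections on closed oriented
$3$-manifolds span a subspace of $\R/\Q$ of infinite dimension over $\Q$.
In particular, they are not all rational.
\end{cor}

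\begin{proof}
A rational tetrahedron has vanishing Dehn invariant. By \eqref{dupont} and
Theorem~\ref{mainthm}, the values of $\hat c_2$ span a subspace of $\R/\Q$ of
infinite dimension. By \cite{Thom}, every integral homology class of degree three is
the image of the fundamental class of a closed oriented $3$-manifold under a
continuous map. A map from such a manifold to $BSU(2)^\delta$ determines a flat
$SU(2)$ connection on it.
\end{proof}

\medskip

\begin{rem}{\rm
The restriction $n\geq3$ in Corollary~\ref{alldim} is necessary, since the area of a
spherical triangle is the sum of its angles minus $\pi$.}
\end{rem}

\medskip

\begin{rem}{\rm
For each large $s$, the proof gives a finite list of rational tetrahedra that
contains some whose volume is not in $\pi^2\Q$, but it does not single one out.
We do not prove the stronger expectation that almost all rational tetrahedra have
this property, nor that any of the ratios $\Vol(\Sigma)/\pi^2$ is transcendental.}
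\end{rem}

\end{document}
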